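\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fc}{\mathfrak{c}}
\renewcommand{\Re}{\operatorname{Re}}
\allowdisplaybreaks

\title[The well-posedness threshold for dispersion generalized Benjamin-Ono]
{Five-wave resonances and the well-posedness threshold for the periodic dispersion generalized Benjamin-Ono equations}
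\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the periodic dispersion generalized Benjamin-Ono equation with $1<\alpha<2$ is locally well-posed in $H^s(\T)$ down to $s>\max(1-\alpha,\frac{2-3\alpha}{5})$. For a dense set of $\alpha\in(\frac32,2)$ we show that this exponent is optimal: for each $s<\frac{2-3\alpha}{5}$, two smooth approximations of the same datum in $H^s$ can lead to different limits on every time interval. The well-posedness proof transplants the Birkhoff coordinates of the cubic Schr\"odinger equation to each dyadic frequency window. The non-uniqueness is caused by unstable five-wave resonances, which carry a perturbation from infinite frequency to finite frequencies in finite time.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the Cauchy problem
\begin{equation}\label{eq: dgbo}
\begin{cases}
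\partial_t u+\partial_x|D|^{\alpha}u+\partial_x(u^2)=0,\\
u(x,0)=g\in H^s(\T),
\end{cases}
\qquad (x,t)\in\T\times[-T,T],
\end{equation}
where $u$ is real, $D=-i\partial_x$ and $1<\alpha<2$. The flow preserves the mean, the $L^2$ norm and the Hamiltonian
\[
H(u)=H_2(u)+\frac13\int_\T u^3,\qquad H_2(u)=\frac12\int_\T u|D|^\alpha u ,
\]
and smooth data have global smooth solutions \cite{MV}. A Galilean transformation reduces matters to mean-zero solutions. We call \eqref{eq: dgbo} \emph{locally well-posed} in $H^s$ if, on each ball of $H^s$, the solution map extends from smooth data to a continuous map into $C([-T,T],H^s)$ for some $T>0$.

The optimal range of $s$ is known at the two integrable ends of the family. It is $s>-\frac12$ for the Benjamin-Ono equation $\alpha=1$, by G\'erard, Kappeler and Topalov \cite{GKT}. It is $s\ge-1$ for the KdV equation $\alpha=2$, by Kappeler and Topalov \cite{KT} and Molinet \cite{M}. In between, Molinet and Vento \cite{MV} obtained well-posedness for $s\ge1-\frac\alpha2$. Schippa \cite{S1} reached $s>\frac32-\alpha$ when $\alpha\le\frac32$, and $s=0$ when $\alpha>\frac32$. Shin \cite{Sh} then proved local well-posedness for $s>\frac{1-\alpha}2$ when $\alpha>\frac32$, and pointed out that the flow is not analytic below this exponent. For the problem on $\R$, see \cite{HIKK,AL}.

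For KdV, analyticity is lost at $-\frac12$, while continuity survives down to $-1$. We ask where continuity is lost when the equation is not integrable.

\subsection{Main results} Set
\[
s_\alpha:=\max\Big(1-\alpha,\frac{2-3\alpha}5\Big)=
\begin{cases}1-\alpha,&1<\alpha\le\frac32,\\[2pt] \frac{2-3\alpha}5,&\frac32\le\alpha<2.\end{cases}
\]

\begin{thm}\label{thm: lwp}
Let $1<\alpha<2$ and $s_\alpha<s\le\frac{1-\alpha}2$. Then \eqref{eq: dgbo} is locally well-posed in $H^s(\T)$.
\end{thm}

For $\alpha>\frac32$, this theorem and \cite{Sh} cover all $s>s_\alpha$. The next result shows that $s_\alpha$ cannot be lowered on any subinterval of $(\frac32,2)$.

\begin{thm}\label{thm: ill}
There is a dense set $\mathscr D\subset(\frac32,2)$ with the following property. Let $\alpha\in\mathscr D$ and $s<\frac{2-3\alpha}5$. Then there are $T>0$, a datum $g$ of arbitrarily small $H^s$ norm, and two sequences of smooth data $g_n^{\pm}\to g$ in $H^s$, whose solutions converge in $C([0,T],H^s)$ to limits $u^\pm$ that do not coincide on any interval $[0,T']$, $0<T'\le T$.
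\end{thm}

\begin{remark}
The threshold $\frac{2-3\alpha}5$ lies above the scaling exponent $\frac12-\alpha$, and also above the line $-\frac\alpha2$ joining the two integrable thresholds. It tends to $-\frac45$ as $\alpha\to2$. Thus the $H^{-1}$ theorem for KdV does not survive arbitrarily small changes of the dispersion exponent.
\end{remark}

\begin{remark}
Non-unique weak solutions of KdV are known, see \cite{GMPR}. Theorem \ref{thm: ill} is of a different kind, since both $u^+$ and $u^-$ are strong limits of smooth solutions of the unmodified equation.
\end{remark}

\begin{remark}
The set $\mathscr D$ consists of those $\alpha$ for which $\sum_{a=1}^5q_a=\sum_{a=1}^5q_a|q_a|^\alpha=0$ has a nondegenerate integer solution, in the sense of Section \ref{section: resonance}. It is countable. We do not prove optimality for other values of $\alpha$. We also do not treat $s=s_\alpha$, and Theorem \ref{thm: lwp} is local in time.
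\end{remark}

\subsection{Basic notations}
\begin{itemize}[leftmargin=2em]
\item $\T=\R/2\pi\Z$ has total measure one. We write $\|\cdot\|_p$ for the $L^p(\T)$ norm, $u_k$ for Fourier coefficients, and $P_N$ for the projection to $N\le|k|<2N$. The numbers $K,L,M,N$ are dyadic.
\item Let $X_F=\partial_x\nabla F$ and $\{F,G\}=dF[X_G]$. After reflecting $x$, equation \eqref{eq: dgbo} becomes $\partial_tu=X_H(u)$, that is,
\[
\partial_t u_k=i\omega(k)u_k+ik(u^2)_k,\qquad\omega(k)=k|k|^\alpha.
\]
\item For a symbol $m$ on $\{k_1+\dots+k_n=0\}$, put $\Sigma[m](u)=\sum m\,u_{k_1}\cdots u_{k_n}$. Let $k_{ab}=k_a+k_b$ and $\Omega_n=\sum\omega(k_a)$. Then $\{H_2,\Sigma[m]\}=-\Sigma[i\Omega_nm]$. A \emph{block} is a set on which every $|k_a|$ has a fixed dyadic size. We sort these sizes as $N_1\approx N_2\ge N_3\ge\dots\ge N_n$.
\item We fix $0<r\le\sigma$ with $r+\sigma=\alpha-1$, and $\kappa\in\R$ such that
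\begin{equation}\label{eq: parameters}
100|\kappa|\le\min(r,2-\alpha),\qquad r-\sigma<2\kappa<5(r-r_*),\qquad r_*:=\tfrac{2\alpha-3}5 .
\end{equation}
If $s=-\sigma$ is as in Theorem \ref{thm: lwp}, one can take $\kappa>0$. We put
\[
\theta=1-\tfrac\alpha2+\kappa,\qquad\Lambda=\Lambda_N=N^{\alpha-1},\qquad\rho_N=\Lambda_NN^{-2r},\qquad\tau_N=\Lambda_N^{-1}N^{r-2\kappa}.
\]
\item The number $\epsilon>0$ is small in terms of these parameters, and $N^{a+}$ means $N^{a+C\epsilon}$. The letter $c$ denotes small positive constants.
\item For $j=0,1,2$ and $1\le\beta\le\infty$, let
\[
\|u\|_{(j),\beta}=\sup_NN^{-\sigma-j\theta}\max\big(\|P_Nu\|_2,\ \beta^{-1}N^{-\epsilon}\|P_Nu\|_6\big),\qquad\|u\|_{(j)}=\|u\|_{(j),\infty}.
\]
\end{itemize}

\subsection{Comments on the proof}
Here is a heuristic for the exponent. Consider waves of frequency $N$ and amplitude $N^\sigma$. Four-wave resonances shift their frequencies by $\rho_N=N^{1-\alpha+2\sigma}$. Five-wave resonances change their amplitudes at the relative rate $N^{1-2\alpha+3\sigma}$. Together the two effects form a pendulum whose squared frequency is the product $N^{2-3\alpha+5\sigma}$. This is bounded exactly when $-\sigma\ge\frac{2-3\alpha}5$.

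To reach this exponent we must control the nonresonant interactions of nearby frequencies. One normal form step gains only $N^{-2r}$ on them, and it creates resonant terms of higher order. We treat all orders at once. After the three-wave terms are removed, the function $D^{1-\alpha}u$, restricted to a dyadic window and normalized, almost follows a flow of the defocusing NLS hierarchy. We estimate it in the Birkhoff coordinates of that hierarchy. The errors created at the ends of the window become small after averaging over its position.

Several ideas come from earlier work. Normal forms were applied to \eqref{eq: dgbo} in \cite{S1,Sh}. Removing interactions continuously, in decreasing order of their resonance function, is the flow equation method of \cite{GW,W}. The separate treatment of amplitudes and phases goes back to \cite{TT,NTT}, and we use frequency dependent time steps as in \cite{KTz}. Hamiltonian normal forms are combined with Strichartz estimates in \cite{BGR}. The Benjamin-Ono Birkhoff map is used in \cite{GL} to treat a lower order perturbation of that equation. Our trace expansion is a variant of those in \cite{KVZ}. Resonant pendula and chains of resonant sets occur in \cite{GT,CKSTT}. The finite-time inverse cascade of errors was proposed by Lorenz \cite{L} for turbulence; see \cite{MR} for a rigorous discrete model.

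\subsection{Outline of the paper}
Section \ref{section: resonance} studies resonances and constructs $\mathscr D$. Section \ref{section: normal form} removes the three-wave interactions. Section \ref{section: hierarchy} collects facts on the NLS hierarchy, which are transferred to \eqref{eq: dgbo} in Section \ref{section: coordinates}. The two theorems are proved in Sections \ref{section: lwp} and \ref{section: ill}.

\section{Analysis of the resonance functions}\label{section: resonance}
Let $\delta(k,l)=\omega(k+l)-\omega(k)-\omega(l)$ and $\delta_{ab}=\delta(k_a,k_b)$. We use the standard bounds
\begin{equation}\label{eq: resonance}
|\delta(k,l)|\approx\max(|k|,|l|)^\alpha\min(|k|,|l|,|k+l|),\qquad|\Omega_4|\approx N_1^{\alpha-2}|k_{12}k_{13}k_{14}|;
\end{equation}
see \cite[Lemmas 2.1 and 2.2]{Sh}. By homogeneity they hold for real arguments. Define
\[
p(k,l)=\frac{k+l}{\delta(k,l)},\qquad p(k,-k)=-\frac1{\omega'(k)},\qquad h(k,l)=p(k,l)+p(k,-l).
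\]
For $|k|\approx|l|$, the function $p$ is a smooth nonvanishing function of $k$, $l$ and $|k+l|^\alpha$. In particular it is $C^1$. The function $h$ is symmetric, and even in each variable. For $0<l<k$, put $t=l/k$ and $e(t)=((1+t)^{\alpha+1}-1)/t$. Then
\begin{equation}\label{eq: h}
k^\alpha h(k,l)=\frac1t\Big(\frac{1+t}{e(t)-t^\alpha}-\frac{1-t}{e(-t)-t^\alpha}\Big)=\frac{2-\alpha}{\alpha+1}+h_1t^\alpha+h_2t^2+O(t^{2\alpha}+t^4).
\end{equation}
This is an analytic function of $(t^\alpha,t^2)$ near the origin, and $h_2=\frac{\alpha(\alpha+2)}{12(\alpha+1)}\ne0$. We also set
\[
\gamma=-2p(1,1)-4p(1,-1)=\frac4{\alpha+1}-\frac2{2^\alpha-1}>0,\qquad\tilde h(k,l)=-4h(k,l)-\gamma|k|^{-\alpha}\mathbf 1_{|k|=|l|}.
\]

A \emph{five-wave resonance} is a point $q\in(\R\setminus\{0\})^5$ with distinct $|q_a|$ and $\sum q_a=\sum\omega(q_a)=0$. Its amplitude is
\[
\mathcal A(q)=\sum p(q_a,q_b)\,p(q_c,q_d),
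\]
summed over the $15$ choices of two disjoint pairs $\{a,b\},\{c,d\}$. Put $c_b=\sum_aq_a\tilde h(q_a,q_b)$. We call $q$ \emph{nondegenerate} if:
\begin{enumerate}[label=(N\arabic*)]
\item $\mathcal A(q)\ne0$;
\item $c_1c_2<0$ and $\sum q_bc_b\ne0$;
\item $\sum q_a^3\ne0$ and $\sum q_a|q_a|^{-\alpha-2}\ne0$;
\item the only $n\in\Z^5$ with $\sum|n_a|\le5$ and $n\cdot q=0$ are $0$ and $\pm(1,1,1,1,1)$.
\end{enumerate}

\begin{lem}\label{lem: dense}
The set $\mathscr D$ of $\alpha\in(\frac32,2)$ admitting a nondegenerate resonance $q\in\Z^5$ is dense.
\end{lem}

\begin{proof}
Fix $0<l<k=1$. For small $\eta\neq0$, the implicit function theorem gives resonances
\[
q=\big(k+\tfrac{x\eta}2,\,-k+\tfrac{x\eta}2,\,l+\tfrac{y\eta}2,\,-l+\tfrac{y\eta}2,\,\eta\big),\qquad x+y=-1,\quad x+l^\alpha y=o(1).
\]
We have $\omega'(q_a)p(q_a,\eta)=q_a/\eta+1-\frac\alpha2+o(1)$ for $a\le4$. In $\mathcal A(q)$, group the terms containing $p(q_1,\eta)$ with those containing $p(q_2,\eta)$, and do the same for $q_3,q_4$. The poles cancel, and as $\eta\to0$,
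\[
\mathcal A(q)\to\mathcal A_0=\frac1{\omega'(k)\omega'(l)}+p(k,l)^2+p(k,-l)^2+\mathcal U(k,l,x,y)+\mathcal U(l,k,y,x).
\]
Here $x=l^\alpha/(1-l^\alpha)$, $y=-1-x$, and
\[
\omega'(k)\,\mathcal U(k,l,x,y)=\big((1-\alpha)x+2-\alpha\big)\Big(h(k,l)-\frac1{\omega'(l)}\Big)-kx\,\partial_kh-ky\,\partial_l\big(p(k,l)-p(k,-l)\big).
\]
The function $\mathcal A_0$ is analytic in $(\alpha,l)\in(1,\infty)\times(0,1)$. For $\alpha>4$ and $l\to0$, \eqref{eq: h} gives
\[
\mathcal A_0=\frac1{\omega'(l)}\Big(h+l\partial_lh-\frac{2-\alpha}{\alpha+1}\Big)+O(l^{-2})=\frac{3h_2+o(1)}{\alpha+1}\,l^{2-\alpha}\ne0 .
\]
Hence, for a dense set of $\alpha\in(\frac32,2)$, we can choose $l$ with $\mathcal A_0\ne0$. Then (N1) holds for small $\eta$.

As $\eta\to0$ we have $c_b\to-\gamma q_b|q_b|^{-\alpha}$ for $b\le4$, while $q_5c_5=O(|\eta|^{2-\alpha})$. This gives (N2). Next, $\sum q_a^3=3y\eta(l^2-l^\alpha)+o(\eta)$, and the term $a=5$ dominates the second sum in (N3). Finally,
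\[
\partial_\alpha\sum\omega(q_a)=y\eta\,\omega'(l)\log l+o(\eta)\ne0 .
\]
So every nearby $q'$ with $\sum q'_a=0$ is a resonance for a nearby exponent, and (N1)--(N3) persist. Choose $q'$ rational and outside the finitely many hyperplanes excluded by (N4), and clear denominators.
\end{proof}

\section{Normal form reduction}\label{section: normal form}

\begin{prop}\label{prop: normal form}
Let $A\ge1$. There is a canonical transformation $\Psi$, commuting with translations, such that $\Psi^{\pm1}$ are defined for $\|v\|_{(0)}\le2A$, preserve smoothness, and have the following properties. Constants may depend on $A$.
\begin{enumerate}[label=(\alph*)]
\item $\Psi^{\pm1}$ are Lipschitz for $\|\cdot\|_{(0)}$ and for $\|\cdot\|_{(1)}$, and $\|P_N(\Psi^{\pm1}(v)-v)\|_2\le N^{\sigma-r/2}$.
\item We have $H\circ\Psi=H_2+C+Z+\cR$. Here $C$ is cubic and depends on finitely many modes, $Z$ is the quartic form of Lemma \ref{lem: quartic}, and $\cR$ vanishes to fifth order. If $\|v\|_{(0),\beta}\le A$ and $\psi=P_N\psi$, then
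\begin{align}
\|P_NX_Z(v)\|_2&\lesssim\beta^3\rho_NN^{\sigma+},\label{eq: XZ}\\
|\langle X_\cR(v),\psi\rangle|&\lesssim\beta^6N^{r-2\kappa}\big(\|\psi\|_2+\beta^{-1}\|\psi\|_6\big).\label{eq: XR}
\end{align}
For two such functions $v,v'$, the differences of these vector fields obey the same bounds multiplied by $N^\theta\|v-v'\|_{(1),\beta}$.
\item Let $\cR_5$ be the quintic part of $\cR$. Suppose that $\|v^\sharp\|_{(0),\beta}\lesssim1$ and $\|P_L(v-v^\sharp)\|_2\lesssim L^{\sigma-r}$ for all $L$. Then $X_\cR(v)-X_{\cR_5}(v^\sharp)$ obeys \eqref{eq: XR} even if the upper bound in \eqref{eq: parameters} is relaxed to $2\kappa<5(r-r_*)+\frac r{10}$.
\end{enumerate}
\end{prop}

\subsection{Symbols}
We write $m=\cO(B)$ on a block if $m$ agrees there with the Fourier transform of a measure of mass $\lesssim N_1^\epsilon B$. Such bounds can be multiplied, and they allow us to apply H\"older's inequality to $\Sigma[m]$.

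Suppose that $x_1,\dots,x_{n-1}$ are frequencies, or sums of frequencies, which form coordinates. Call $m$ \emph{regular of size $B$} in these coordinates if $|\partial^\nu m|\lesssim B\prod|x_i|^{-\nu_i}$ for all $\nu$. A regular symbol is $\cO(B)$. Indeed, each dyadic piece in the $x_i$ has an integrable inverse Fourier transform, and there are logarithmically many pieces. Slices $x_i=0$ are treated in the same way. Sharp dyadic cutoffs are $\cO(1)$.

\subsection{The generators}
Let $\chi\in C_c^\infty(\R)$ be even and equal to one near $0$. For $\mu\ge\mu_0\gg1$ define
\[
C_\mu=\tfrac13\Sigma[\chi(\Omega_3/\mu)],\qquad F^3_\mu=\tfrac i{3\mu}\Sigma[\chi'(\Omega_3/\mu)].
\]
Then $\mu\partial_\mu C_\mu+\{H_2,F^3_\mu\}=0$. The quadratic field $X_{F^3_\mu}$ has symbol
\begin{equation}\label{eq: f}
f(k,l)=\frac{k+l}\mu\chi'\Big(\frac{\delta(k,l)}\mu\Big)=\cO\big(|k|^{1-\alpha}|l|^{-1}\big),\qquad|l|\lesssim|k|.
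\end{equation}
With $G(x,y)=\chi'(x)\chi(y)-\chi(x)\chi'(y)$, we have $\{C_\mu,F_\mu^3\}=\Sigma[m_\mu]$, where
\begin{equation}\label{eq: m}
m_\mu=\frac16\sum\frac{k_{ab}}\mu G\Big(\frac{\delta_{ab}}\mu,\frac{\delta_{cd}}\mu\Big).
\end{equation}
The sum runs over the three pairings $ab|cd$ of $\{1,2,3,4\}$.

Let $\Pi$ be an even symmetric cutoff with $|\partial^\nu\Pi|\lesssim\prod|k_a|^{-\nu_a}$. We take it supported where $N_3\approx N_4$, and equal to one when the two smallest $|k_a|$ differ by a factor at most $10$. Put
\[
\zeta_\mu=\Pi\int_\mu^\infty m_{\mu'}\frac{d\mu'}{\mu'},\qquad Z_\mu=\Sigma[\zeta_\mu],\qquad F^4_\mu=\Sigma\Big[\frac{(1-\Pi)m_\mu}{i\Omega_4}\Big].
\]
Then $\mu\partial_\mu Z_\mu+\{C_\mu,F^3_\mu\}+\{H_2,F^4_\mu\}=0$.

\begin{lem}\label{lem: quartic}
The symbol $\zeta_\mu$ is a sum of at most three symbols which, after relabeling comparable frequencies, are regular of size $N_1^{-\alpha}$ in $(k_1,k_3,k_{12})$. The symbol of $F^4_\mu$ is $\cO(N_1^{-2\alpha}N_3^{-1})$. Both vanish unless $\mu\lesssim N_1^\alpha N_3$.

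Let $Z=Z_{\mu_0}$, $\zeta=\zeta_{\mu_0}$, and let $|k|$ be large. The terms of $(X_Z(v))_k$ with $\Omega_4=0$ add up to $i\mathsf n_kv_k$, where
\begin{equation}\label{eq: shift}
\mathsf n_k=k\sum_{l>0}\tilde h(k,l)|v_l|^2 .
\end{equation}
If $k=k_1-k_2+k_3$ and $0<|k-k_1|,|k-k_3|\le K\ll k$, then
\begin{equation}\label{eq: diagonal}
12\zeta(-k,k_1,-k_2,k_3)=\gamma k^{-\alpha}\big(1+O(K/k)\big).
\end{equation}
\end{lem}

\begin{proof}
Label the frequencies so that $|k_a|\approx N_a$. The term $12|34$ of \eqref{eq: m} is supported where $\mu\approx N_1^\alpha|k_{12}|$. It is regular of size $N_1^{-\alpha}$, in $(k_1,k_3,k_{12})$ if $N_3\approx N_4$ and in $(k_1,k_3,k_4)$ otherwise. If $N_3\approx N_1$, the same applies to the other two terms after relabeling.

Let $N_3\ll N_1$. Since $\delta(-k-l,l)=\delta(k,l)$, the other two terms add up to
\[
\phi(k_1,k_{13},k_{13})-\phi(k_{14},k_1,k_{14}),\qquad\phi(x,y,z)=\frac z{6\mu} G\Big(\frac{\delta(x,k_3)}\mu,\frac{\delta(y,k_4)}\mu\Big).
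\]
Here $\mu\approx N_1^\alpha N_3$, so $\phi$ has size $N_1^{1-\alpha}N_3^{-1}$. Each derivative in $x,y,z$ gains $N_1^{-1}$, and the two arguments differ by $O(N_3)$. The difference is therefore regular of size $N_1^{-\alpha}$ in $(k_1,k_3,k_4)$. Moreover $(1-\Pi)/\Omega_4$ is regular of size $N_1^{-\alpha}N_3^{-1}$, by \eqref{eq: resonance}. This proves the first assertions.

For large $N_1$ we may integrate in $\mu$ from $0$. The pairing $ab|cd$ then contributes to $6\zeta/\Pi$ the amount
\[
\int_0^\infty G\Big(\frac t{p(k_a,k_b)},-\frac t{p(k_c,k_d)}\Big)dt
\]
if $k_{ab}\ne0$, and nothing if $k_{ab}=0$. The integral is smooth in the two values of $p$, and equals $-p$ when they agree. Since $p$ is $C^1$, this gives \eqref{eq: diagonal}. It also gives $6\zeta(-k,k,l,-l)=-h(k,l)$ for $|l|\ne|k|$, and $6\zeta(-k,k,k,-k)=-p(k,k)$. Counting permutations, we obtain \eqref{eq: shift}.
\end{proof}

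\begin{lem}\label{lem: quintic}
There is a real quintic form $F^5_\mu$ such that
\[
Q_\mu:=\{Z_\mu,F^3_\mu\}+\{C_\mu,F^4_\mu\}+\{H_2,F^5_\mu\}
\]
has symbol $\cO(N_1^{-\alpha}N_3^{-\alpha})$. The symbol of $F^5_\mu$ is $\cO(N_1^{-2\alpha}N_3^{-\alpha}N_5^{-1})$ and vanishes unless $\mu\lesssim N_1^\alpha N_5$.
\end{lem}

\begin{proof}
Call a symbol good if it is $\cO(N_1^{-\alpha}N_3^{-\alpha})$. In the first two brackets, a quartic symbol lives on a block $M_1\ge\dots\ge M_4$, and one of its frequencies, of size $K$, is split into two frequencies of sizes $L\ge L'$.

\noindent\textbf{Case 1: $\{C_\mu,F^4_\mu\}$.}
The symbol is $\cO(KM_1^{-2\alpha}M_3^{-1})$, and $KL^{\alpha-1}L'\lesssim\mu\lesssim M_1^\alpha M_3$. If $L\lesssim M_1$, then $N_1\approx M_1$ and $N_3\lesssim\max(M_3,L')$, so that $KN_3^\alpha\lesssim M_1^\alpha M_3$. If $L\gg M_1$, then $N_1\approx L\approx L'$ and $N_3\approx M_1$. In both cases the symbol is good.

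\noindent\textbf{Case 2: $\{Z_\mu,F^3_\mu\}$ with $L'\gtrsim M_4$.}
Now $M_3\approx M_4$, and the symbol is $\cO(M_1^{-\alpha}L^{1-\alpha}/L')$. If $L\approx L'$, then $N_1N_3\approx M_1L$. If $L\gg L'$, then $L\approx M_1\approx N_1$ and $L'\approx N_3$. Again the symbol is good.

\noindent\textbf{Case 3: $\{Z_\mu,F^3_\mu\}$ with $L'\ll M_4$.}
Write $\eta=k_5$ for the smallest frequency, so $|\eta|\ll N_4\approx N_3$. The symbol is a constant multiple of
\[
S=\sum_{a=1}^4f(k_a,\eta)\,\zeta_\mu(k_1,\dots,k_a+\eta,\dots,k_4).
\]
Let $f_0(k)=\frac k\mu\chi'(\omega'(k)\eta/\mu)$. This function is odd in $k$ and has size $|k|^{1-\alpha}/|\eta|$, and $f(k,\eta)-f_0(k)=\cO(|k|^{-\alpha})$. Consider one regular piece $\varrho(k_1,k_3,k_{12})$ of $\zeta_\mu$, and put $n=-k_{34}$. Shifting $k_1$, $k_2$ or $k_3$ by $\eta$, with the last argument of $\varrho$ fixed, produces good errors. So, up to good terms, this piece contributes
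\[
\varrho(k_1,k_3,n)\big(f_0(k_1)+f_0(n-k_1)\big)+\varrho(k_1,k_3,n-\eta)\big(f_0(k_3)+f_0(k_4)\big).
\]
By oddness, $f_0(k_3)+f_0(k_4)=n\,\cO(N_3^{-\alpha}/|\eta|)$. Also
\[
n\big(\varrho(k_1,k_3,n-\eta)-\varrho(k_1,k_3,n)\big)=\cO(|\eta|N_1^{-\alpha}),
\]
trivially if $|n|\lesssim|\eta|$, and by the mean value formula otherwise. We are left with $\varrho(k_1,k_3,n)\sum_af_0(k_a')$, where $k'=(k_1,k_2+\eta,k_3,k_4)$ has zero sum. We claim that
\[
\sum_af_0(k'_a)=\Omega_4(k')\,\cO\big(N_1^{-\alpha}N_3^{-\alpha}|\eta|^{-1}\big).
\]
If $N_3\ll N_1$, divide the sum and $\Omega_4$ by $n$, and note that $\Omega_4/n$ is regular and comparable to $N_1^\alpha$. If $N_3\approx N_1$, both functions are smooth at scale $N_1$ and vanish on the planes $k'_{12}=0$, $k'_{13}=0$, $k'_{14}=0$. Divide both by $k'_{12}k'_{13}k'_{14}$ and use \eqref{eq: resonance}. This proves the claim.

Finally, $\Omega_4(k')=\Omega_5+\cO(N_1^\alpha|\eta|)$. Hence $S$ is a good symbol plus $\Omega_5\,\cO(N_1^{-2\alpha}N_3^{-\alpha}N_5^{-1})$. We choose $F_\mu^5$ to cancel the last term, and take its real part.
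\end{proof}

\subsection{Proof of Proposition \ref{prop: normal form}}
Let $F_\mu=F^3_\mu+F^4_\mu+F^5_\mu$ and $K_\mu=H_2+C_\mu+Z_\mu$. By construction,
\begin{equation}\label{eq: E}
\mu\partial_\mu K_\mu+\{K_\mu,F_\mu\}=Q_\mu+\{C_\mu,F^5_\mu\}+\{Z_\mu,F^4_\mu+F^5_\mu\}=:\mathcal E_\mu .
\end{equation}
In the multilinear estimates below, the inputs have norm one in spaces $\|\cdot\|_{(j_i),\beta}$ with $j=\sum j_i\le2$.

\noindent\textbf{Step 1: vector fields.}
Let $\cO(B)$ be the symbol bound of $F^3_\mu$, $F^4_\mu$, $F^5_\mu$ or $\mu^{-1}C_\mu$; for the two cubic forms, $B=N_1^{-\alpha}N_3^{-1}$. In each case
\[
B\prod_{a\ge3}N_a^{\sigma+\frac12}\lesssim N_1^{-\alpha}N_n^\sigma .
\]
To estimate the Hamiltonian vector field at output frequency $N$ in $L^2$ or $L^6$, place the highest input in that space and the others in $L^2$. Bernstein's inequality costs $\prod_{a\ge3}N_a^{1/2}$. Since $2\sigma-\alpha+2\theta=2\kappa-2r$, the block contributes
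\[
\lesssim NN_1^{2\sigma-\alpha+j\theta+}\lesssim N^{\sigma+j\theta}N_1^{-r+},
\]
with one factor $\beta$ in the $L^6$ case. These fields are thus bounded into $\|\cdot\|_{(j),\beta}$, uniformly in $\beta$, and gain $r/2$ derivatives. For $F_\mu$ we also gain $\mu^{-c}$, because $N_1\gtrsim\mu^{1/3}$. The same argument gives $\|X_{F_\mu}(v)\|_{H^m}\lesssim_m\mu^{-c}\|v\|_{H^m}$ for $m\ge0$, when $\|v\|_{(0)}$ is bounded.

Define $\Psi_\mu$ by $\mu\partial_\mu\Psi_\mu=X_{F_\mu}\circ\Psi_\mu$ and $\Psi_{\mu_0}=\mathrm{id}$. For $\mu_0$ large, this flow exists up to $\mu=\infty$, and so does the backward flow. By Gronwall's inequality, $\Psi_\mu-\mathrm{id}$ and its first two derivatives obey the bounds just stated, with a factor $\mu_0^{-c}$. Thus $\Psi=\Psi_\infty$ satisfies (a). Since $K_\infty=H$, \eqref{eq: E} gives the expansion in (b), with
\[
C=C_{\mu_0},\qquad\cR=\int_{\mu_0}^\infty\mathcal E_\mu\circ\Psi_\mu\,\frac{d\mu}\mu,\qquad\cR_5=\int_{\mu_0}^\infty Q_\mu\frac{d\mu}\mu .
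\]

For $X_{Z_\mu}$ we put the three inputs in $L^6$. Since $N_3\approx N_4$, a block contributes $\beta^3N^{1+\sigma}N_1^{2\sigma-\alpha+j\theta+}$ in $L^2$. Summing over $N_1\gtrsim N$,
\begin{equation}\label{eq: XZj}
\|P_NX_{Z_\mu}\|_2\lesssim\beta^3\rho_NN^{\sigma+j\theta+}.
\end{equation}

\noindent\textbf{Step 2: forms.}
By H\"older's inequality, a block of $Q_\mu$ contributes
\begin{equation}\label{eq: main count}
\beta^5N_1^{2\kappa-2r+}N_3^{\sigma-\alpha}N_4^\sigma N_5^\sigma\le\beta^5N_1^{2\kappa-2r+}N_3^{5r_*-3r}\lesssim\beta^5N_1^{-c}.
\end{equation}
The last inequality uses $2\kappa<5(r-r_*)$. Next, $\{C_\mu,F^5_\mu\}=-d(\mu F^5_\mu)[\mu^{-1}X_{C_\mu}]$. The symbol of $\mu F^5_\mu$ is good, so Step 1 and \eqref{eq: main count} apply.

In $\{Z_\mu,F\}=-dF[X_{Z_\mu}]$ we use \eqref{eq: XZj}, and put three other factors in $L^6$. For $F=F^5_\mu$ the lowest remaining factor goes in $L^\infty$, at a cost of at most $N_3^{1/2}$. The resulting bounds are
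\[
\beta^6N_1^{2\kappa-2r-1+}N_3^{2\sigma-1}\quad\text{for }F^4_\mu,\qquad\beta^6N_1^{2\kappa-2r-1+}N_3^{2\sigma-\alpha+\frac12}\quad\text{for }F^5_\mu .
\]
Both are $\lesssim\beta^6N_1^{-c}$, as $\sigma<\alpha-1<1$. So the multilinear forms in $\mathcal E_\mu$ are $O(\beta^6\mu^{-c})$. By the chain rule,
\[
|d\cR(v)[\psi]|\lesssim\beta^6\|\psi\|_{(2),\beta},\qquad|d^2\cR(v)[\psi,\psi']|\lesssim\beta^6\|\psi\|_{(1),\beta}\|\psi'\|_{(1),\beta}.
\]
Replace $\psi$ by $\partial_x\psi$ and note that $1-\sigma-2\theta=r-2\kappa$. This proves (b).

The condition $2\kappa<5(r-r_*)$ was used only in \eqref{eq: main count}. In the difference considered in (c), each use of \eqref{eq: main count} involves a better factor. Either that factor gains $r/2$ derivatives by Step 1, or it is $v-v^\sharp$, which gains $r/10$ derivatives in $L^5$ by interpolation. We may thus replace $N_5^\sigma$ by $N_5^{\sigma-r/10}$ in \eqref{eq: main count}. This proves (c). \qed

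\section{Preliminary lemmas on the NLS hierarchy}\label{section: hierarchy}
In this section $b:\T\to\C$, and a Hamiltonian $\cH$ generates the vector field $i\partial\cH/\partial\bar b$. When we speak of holomorphic maps, $b$ and $\bar b$ are independent variables. Let
\[
\mathbb L_b=\begin{pmatrix}D&b\\ \bar b&-D\end{pmatrix}\quad\text{on }L^2(\R/4\pi\Z,\C^2)
\]
be the Zakharov--Shabat operator. We use the following theorem, rescaled to our conventions.

\begin{thm}[Gr\'ebert--Kappeler \cite{GK}]\label{thm: GK}
There is a canonical real analytic diffeomorphism $\Phi:L^2(\T,\C)\to\ell^2(\Z,\C)$. For each integer $m\ge0$ it restricts to an analytic diffeomorphism of $H^m$ onto the corresponding weighted $\ell^2$ space. It satisfies $\|\Phi(b)\|_{\ell^2}=\|b\|_2$ and $\Phi(b)=(b_k)_k+O(\|b\|_2^3)$. If $|\Phi(b)_k|=|\Phi(b')_k|$ for all $k$, then $\mathbb L_b$ and $\mathbb L_{b'}$ have the same spectrum.
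\end{thm}

We only use $\Phi$ on a small ball. We write $z=\Phi(b)$ and $\cI_k=|z_k|^2$. A bounded holomorphic function of $(z,\bar z)$ which is invariant under all rotations $z_k\mapsto e^{i\phi_k}z_k$ is a bounded holomorphic function of $\cI$ on a ball of $\ell^1$. To see this, expand in finitely many modes and evaluate at $z_k=\bar z_k=\sqrt{\cI_k}$.

\subsection{Flows with prescribed dispersion}
Let $\triangle_n=\{a\in\R_+^n:\sum a_i=1\}$, with the measure $da_1\cdots da_{n-1}$. For $|y|\le\pi$ put
\[
\cH_y(b)=\sum_{n\ge1}\frac{(-1)^{n-1}}n\,y^{2n-2}\int_{\triangle_n\times\triangle_n}\int_\T\prod_{i=1}^n\bar b(x_i)\,b(x_i+ya_i)\,dx\,da\,da',
\]
where $x_i=x+y\sum_{m<i}(a_m-a'_m)$. The first term is $\sum_ke^{iky}|b_k|^2$.

\begin{lem}\label{lem: Hy}
For $n\ge2$, the $2n$-linear form in $\cH_y$ is bounded by each of
\begin{equation}\label{eq: Hy bounds}
C^n|y|^{n-1}\prod_{i=1}^{2n}\|b^i\|_2,\qquad C^n|y|^n\prod_{i\le4}\|b^i\|_{p_i}\prod_{i>4}\|b^i\|_2 .
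\end{equation}
Here the arguments $b^i$ may be in any order, $p_i\ge2$ and $\sum p_i^{-1}=1$. On a small ball, $\cH_y(b)=\mathcal G_y(\cI)$, where $\mathcal G_y(\cI)=\sum e^{iky}\cI_k+O(\|\cI\|_{\ell^1}^2)$ is holomorphic and bounded uniformly in $y$.
\end{lem}

\begin{proof}
The $2n$ points at which the functions are evaluated lie within $|y|$ of $x$. They range, with Lebesgue measure, over part of the hyperplane where their alternating sum is $y$. Cover $\T$ by boundedly overlapping intervals $B$ of length $\approx|y|$. Young's inequality bounds the form by $C^n|y|^{n-1}\sum_B\prod_i\|b^i\|_{L^2(B)}$. Both estimates follow from H\"older's inequality.

Let $b$ be smooth, and expand $e^{2iy\mathbb L_b}$ in its Dyson series. The free group translates the two components in opposite directions. A path contributes to the distributional trace only if it closes up. For $0<|y|\le\pi$, this means that it spends the time $y$ in each direction. Using cyclicity of the trace, we find
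\[
\operatorname{tr}e^{2iy\mathbb L_b}=-4\pi y\,\cH_y(b),\qquad0<|y|\le\pi .
\]
So $\cH_y$ is a spectral invariant and $\overline{\cH_y}=\cH_{-y}$. Theorem \ref{thm: GK} and density complete the proof.
\end{proof}

For a real sequence $f(k)=\int_{-\pi}^\pi\hat f(y)e^{iky}dy$, let $\|f\|_\A=\int|\hat f|$. Let $X_f$ be the vector field of $\int\hat f(y)\cH_y\,dy$. Its linear part is $if(D)b$. We also allow $f$ to contain a quadratic polynomial. This corresponds to derivatives of $\cH_y$ at $y=0$, that is, to the mass, momentum and energy of NLS.

Fix a smooth function $\omega_1$ with $\omega_1''\approx1$ on $\R$, equal to $\omega$ on $[1,4]$ and to a single quadratic polynomial outside a compact set. Put $\omega_N(k)=N^{\alpha+1}\omega_1(k/N)$. The compactly supported part $f$ of $\omega_N$ has $\int|y|^n|\hat f|\lesssim_n\Lambda N^{2-n}$. Therefore
\[
X_{\omega_N}(b)=i\omega_N(D)b+i\cC(b)+X^{\ge5}_{\omega_N}(b),\qquad\cC(b)_k=\sum_{k_1-k_2+k_3=k}\fc(k_1,k_2,k_3)b_{k_1}\bar b_{k_2}b_{k_3}.
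\]
The cubic term $\cC$ is a superposition of products of translates, of total mass $O(\Lambda)$. Its symbol, taken symmetric in $k_1,k_3$, satisfies
\begin{equation}\label{eq: c}
|\partial^m\fc|\lesssim\Lambda N^{-|m|},\qquad\fc(k,k,k)=\omega_N''(k)+O(N^{-10}).
\end{equation}
For small $\|b\|_2$, \eqref{eq: Hy bounds} also gives
\begin{equation}\label{eq: tails}
\|X^{\ge5}_{\omega_N}(b)\|_2\lesssim\Lambda N^{-1}\|b\|_6^3\|b\|_2^2,\qquad\|X_\nu(b)-i\nu(D)b\|_2\lesssim\|b\|_2^3\int|y||\hat\nu(y)|\,dy.
\end{equation}

\subsection{Estimates on short time intervals}
Let $I=[t_0,t_1]$ have length at most $\Lambda^{-1}$. On $I\times\T$ define
\[
\|U\|_S=\|U\|_{L^\infty L^2}+\Lambda^{\frac14}\|U\|_{L^4},\qquad\|Y\|_\cY=\inf\big(\|Y_1\|_{L^1L^2}+\Lambda^{-\frac16}\|Y_2\|_{L^{6/5}}\big).
\]
The infimum is over decompositions $Y=Y_1+Y_2$ in which $Y_2$ has frequencies $O(N)$.

\begin{lem}\label{lem: strichartz}
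If $(\partial_t-i\omega_N(D))U=Y+Y_3$, then
\[
\|U\|_S\lesssim\|U(t_0)\|_2+N^{\epsilon/6}\|Y\|_\cY+\Lambda^{-\frac14}\|Y_3\|_{L^{4/3}}.
\]
If $Y_3=0$ and $U$ has frequencies $O(N)$, then also
\[
\big\|\sup\nolimits_I|U_k|\big\|_{\ell^2}+\Lambda^{\frac16}\|U\|_{L^6}\lesssim N^{\epsilon/6}\big(\|U(t_0)\|_2+\|Y\|_\cY\big).
\]
\end{lem}

\begin{proof}
By convexity, $\omega_N(k)+\omega_N(n-k)$ lies in a given interval of length $\Lambda$ for $O(1)$ values of $k$. This gives the $L^4$ bound for free solutions. The $L^6$ bound for free solutions, with an arbitrarily small power loss, is the discrete restriction estimate for the graph of $\omega_1$. It follows from decoupling \cite{BD}; see also \cite{S2}. The remaining bounds follow by duality and the Christ--Kiselev theorem \cite{CK}. For $\sup_I|U_k|$ we apply its maximal form to $Y_2\mapsto\int_Ie^{-it\omega_N(D)}Y_2\,dt$, as a map from $L^{6/5}$ to $\ell^2$.
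\end{proof}

\begin{lem}\label{lem: model}
Let $\|b_0\|_2+\|U\|_S+\int_I\|\nu(t)\|_\A\,dt$ be smaller than a constant independent of $N$. Then
\[
b(t)=e^{i(t-t_0)\omega_N(D)}b_0+U(t)+\int_{t_0}^te^{i(t-t')\omega_N(D)}\big(X_{\omega_N+\nu}(b)-i\omega_N(D)b\big)dt'
\]
has a unique small solution in $S$. It is a bounded holomorphic function of $(b_0,U,\nu)$. If $U=0$, then $\cI$ is constant and $\partial_tz_k=i\Xi_k(\cI,\nu(t))z_k$, where
\begin{equation}\label{eq: Xi}
\Xi_k(\cI,\nu)=\omega_N(k)+\nu(k)+2\sum_l\fc(k,l,l)\cI_l-\fc(k,k,k)\cI_k+O\big(\Lambda\|\cI\|_{\ell^1}^2+\|\nu\|_\A\|\cI\|_{\ell^1}\big).
\end{equation}
The remainder is affine in $\nu$ and holomorphic in $\cI$ on a fixed ball, uniformly in $k$ and $N$.
\end{lem}

\begin{proof}
By \eqref{eq: Hy bounds}, the term of degree $2n-1\ge3$ in $X_{\omega_N}$ has $L^{4/3}(\T)$ norm at most $C^n\Lambda\|b\|_4^3\|b\|_2^{2n-4}$. Also $\|X_\nu(b)\|_2\lesssim\|\nu\|_\A\|b\|_2$. Lemma \ref{lem: strichartz} and the contraction principle give the first part.

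Let $U=0$. The Hamiltonians are functions of $\cI$, so for smooth data each $z_k$ rotates with a frequency depending only on $\cI$ and $\nu(t)$. The contribution of $\nu$ is $\int\hat\nu(y)\partial_{\cI_k}\mathcal G_y\,dy$. To bound that of $\omega_N$, take $\nu=0$. By density, the flow commutes with all rotations of the $z_k$. It therefore has the form $z_k\mapsto e^{i(t-t_0)\omega_N(k)}E_k(t,\cI)z_k$. By the first part and the Schwarz lemma, $E_k$ is holomorphic and uniformly bounded for $|t-t_0|\le\Lambda^{-1}$, and $E_k(t,0)=1$. Hence $|E_k-1|\le\frac12$ on a smaller ball. Taking logarithms, we see that $\Xi_k(\cI,0)-\omega_N(k)$ is holomorphic and $O(\Lambda)$ there.

Finally, the quartic part of the Hamiltonian in the variable $z$ is the average over rotations of its quartic part in the variable $b$, because the two differ by a Poisson bracket with the quadratic part. This identifies the linear terms in \eqref{eq: Xi}.
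\end{proof}

\section{Estimates in Birkhoff coordinates}\label{section: coordinates}
Let $v,v'$ be smooth solutions for the Hamiltonian $H\circ\Psi$ on $[0,T]$, $T\le1$, with $\|v\|_{(0)},\|v'\|_{(0)}\le A$. Constants may depend on $A$. Let $d=\sup_t\|v-v'\|_{(1)}$, and let $\beta(t)\ge1$ be the least number such that
\[
\|v(t)\|_{(0),\beta},\ \|v'(t)\|_{(0),\beta}\le A,\qquad\|(v-v')(t)\|_{(1),\beta}\le d .
\]
We call an estimate at frequency $N$ \emph{Lipschitz} if the difference of the quantities built from $v$ and $v'$ obeys the same bound multiplied by $dN^\theta$. An \emph{$N$-step} is an interval $I$ with $\int_I\beta^6\le\Lambda_N^{-1}$.

\subsection{Strichartz control}
\begin{lem}\label{lem: beta}
On each $N$-step we have the Lipschitz estimates
\begin{equation}\label{eq: step}
\|P_NX_\cR(v)\|_\cY\lesssim\tau_N,\qquad\big\|\sup\nolimits_I|v_k|\big\|_{\ell^2(|k|\approx N)}+\Lambda^{\frac16}\|P_Nv\|_{L^6}\lesssim N^{\sigma+\epsilon/6}.
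\end{equation}
Moreover $\mathcal B:=\int_0^T\beta^6\lesssim T^c$. In particular $[0,T]$ is a union of $O(\Lambda_N)$ consecutive $N$-steps.
\end{lem}

\begin{proof}
By \eqref{eq: XR} and duality, $P_NX_\cR=Y_1+Y_2$ with $\|Y_1\|_2+\beta\|Y_2\|_{6/5}\lesssim\beta^6N^{r-2\kappa}$. This gives the first bound. The second follows from it, \eqref{eq: XZ} and Lemma \ref{lem: strichartz}, since $\tau_N\le N^\sigma$ and $\rho_N=\Lambda N^{-2r}$.

Now cover $[0,T]$ by at most $1+\Lambda\mathcal B$ steps. Together with Bernstein's inequality, this gives
\[
N^{-6\sigma}\int_0^T\|P_Nv\|_6^6\,dt\lesssim\min\big(N^2T,\ N^\epsilon(1+\mathcal B)\big).
\]
The same holds for $v'$ and for $(v-v')/(dN^\theta)$. Multiply by $N^{-6\epsilon}$ and sum. We obtain $\mathcal B\lesssim M^2T+M^{-5\epsilon}(1+\mathcal B)$ for every $M\geq1$. Take $M$ to be a large multiple of $T^{-1/4}$.
\end{proof}

We also record the following Lipschitz consequence of \eqref{eq: XZ}, \eqref{eq: XR} and Bernstein's inequality:
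\begin{equation}\label{eq: crude}
\|P_L(\partial_t-i\omega(D))v\|_2\lesssim\beta^6L^{\sigma+}\big(\rho_L+L^{\frac13-2\kappa}\rho_L^{-1}\big).
\end{equation}

\subsection{Reduction to the hierarchy}
For $\xi\in[1,2]$ let $W_N=\Z\cap[\xi N,2\xi N)$, $N\ge\frac12$. These windows partition the positive integers. We write $\E$ for the average over $\xi$. Put
\[
b=b^N=\mathsf W_Nv,\qquad(\mathsf W_Nv)_k=\Big(\frac\gamma{\alpha(\alpha+1)}\Big)^{\frac12}k^{1-\alpha}\,\mathbf 1_{W_N}(k)\,v_k .
\]
Then $\|b\|_2\lesssim N^{-r}$, and $\omega''(k)|b_k|^2=\gamma k^{1-\alpha}|v_k|^2$ on $W_N$. Let $\chi_N$ be a smooth cutoff to $k\approx N$, equal to one on $[N,4N]$. Define
\[
\nu(k)=\chi_N(k)\Big(-4k\sum_{l>0}h(k,l)|v_l|^2-2\sum_l\fc(k,l,l)|b_l|^2\Big).
\]
By \eqref{eq: shift},
\begin{equation}\label{eq: match}
\nu(k)+2\sum_l\fc(k,l,l)|b_l|^2-\omega''(k)|b_k|^2=\mathsf n_k,\qquad k\in W_N .
\end{equation}

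For $k\approx N$ and $l\approx L$, the functions $h$, $N\partial_kh$ and $L\partial_lh$ are regular of size $\max(N,L)^{-\alpha}$. If $N\not\approx L$ this follows from \eqref{eq: h}. If $N\approx L$ it holds in the coordinates $(k,k-l)$, since $\alpha>1$. Using also \eqref{eq: c}, we can write
\begin{equation}\label{eq: nu}
\hat\nu(y)=\sum_L\int_{-\pi}^\pi\Gamma_L(y,y')\sum_le^{ily'}|b^L_l|^2\,dy',\qquad\iint(1+N|y|+L|y'|)|\Gamma_L|\lesssim\Lambda_Lm_{N,L},
\end{equation}
where $\Gamma_L$ does not depend on $\xi$, and
\[
m_{N,L}=\max(N,L)^{0+}\min\big((L/N)^{\alpha-1},N/L\big).
\]
In particular we have the Lipschitz estimate
\begin{equation}\label{eq: nu size}
\int(1+N|y|)|\hat\nu(y)|\,dy\lesssim\rho_NN^{0+}.
\end{equation}
From now on $N\ge N_*$, where $N_*$ is large in terms of $A$.

\begin{lem}\label{lem: window}
There is a cubic polynomial $\cT=\cT(v)$, with output frequencies $O(N)$, such that $\tilde b=b-\cT$ solves
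\[
\partial_t\tilde b=X_{\omega_N+\nu}(\tilde b)+\mathsf W_NX_\cR(v)+Y'.
\]
On each $N$-step we have the Lipschitz estimates
\begin{equation}\label{eq: T}
\sum_k|\cT_k|\lesssim N^{-3r+},\qquad\E\sup_I\|\cT\|_2\lesssim N^{-1-3r+},\qquad\E\|Y'\|_\cY\lesssim N^{-r/2}\Lambda^{-1}\tau_N .
\end{equation}
In the difference version of the first estimate, $dN^\theta$ may be replaced by $\|v-v'\|_{(0)}$.
\end{lem}

\begin{proof}
Consider the cubic expression $\mathcal M=\mathsf W_NX_Z(v)-i\cC(b)-i\nu(D)b$. By \eqref{eq: match} and \eqref{eq: c}, its resonant terms cancel up to $O(N^{-10})$. We put this error into $Y'$ and drop it from $\mathcal M$. Define $\cT$ by dividing each remaining monomial by $i$ times its resonance function, computed with $\omega_N$ at the output frequency. Then
\[
(\partial_t-i\omega_N(D))\cT=\mathcal M+d\cT\big[(\partial_t-i\omega(D))v\big].
\]
Let $-k_0$ be the output frequency and $k_1,k_2,k_3$ the frequencies of the three factors $v$. Among $|k_{01}|,|k_{02}|,|k_{03}|$, let $n\ge1$ be the smallest and let $K$ be the dyadic size of the middle one. By the Cauchy--Schwarz inequality, a symbol bounded by $1/n$ defines a trilinear operator on $\ell^2$ of logarithmic norm.

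\noindent\textbf{Case 1: terms of $X_Z$ with $N_3\approx N_4\ll N_1$.}
Here $|\Omega_4|\approx N_1^\alpha n$. The contribution to $\|\cT\|_2$ is
\[
\lesssim N^{2-\alpha+\sigma}N_1^{2\sigma-2\alpha+}\lesssim N^{-1-3r+}(N/N_1)^2 .
\]

\noindent\textbf{Case 2: all other terms.}
The inputs have size $\approx N$, and the resonance function has size $\Lambda nK$. Normalize the inputs as in the definition of $b$. Then the symbol of $\mathcal M$ is $O(\Lambda)$. It is $O(\Lambda K/N)$ if $K\approx N$. By \eqref{eq: diagonal} and \eqref{eq: c}, it is also $O(\Lambda K/N)$ if all four $|k_a|$ lie in $W_N$. Such terms contribute $N^{-1-3r+}$.

In the remaining terms $K\ll N$, and all $|k_a|$ lie within $O(K)$ of an endpoint of $W_N$. Their contribution is at most $K^{-1}N^{0+}$ times the product of the $\ell^2$ norms of the inputs on this set. A given frequency belongs to the set for a fraction $O(K/N)$ of the values of $\xi$. Applying the Cauchy--Schwarz inequality in $\xi$ to any two of the inputs, we gain $K/N$ on average. The output has only $O(K)$ modes, so its $\ell^1$ norm is $\lesssim N^{-3r+}$ for every $\xi$.

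\smallskip
These bounds involve only the moduli of the Fourier coefficients. With \eqref{eq: step}, they prove the first two estimates in \eqref{eq: T}. It remains to bound
\[
Y'=-d\cT\big[(\partial_t-i\omega(D))v\big]+i\big(\cC(b)-\cC(\tilde b)\big)+i\nu(D)\cT-X^{\ge5}_{\omega_N}(\tilde b)-\big(X_\nu(\tilde b)-i\nu(D)\tilde b\big).
\]
By \eqref{eq: crude} and the two cases above, the first term has average $L^1L^2$ norm
\[
\lesssim N^{-1-5r+}+N^{-2/3}\Lambda^{-1}\tau_N .
\]
We have $\|b\|_6+\|\tilde b\|_6\lesssim\beta N^{-r+}$. So the second term is $\lesssim\Lambda\beta^2N^{-2r+}\|\cT\|_2$ in $L^{6/5}(\T)$, and its average $\cY$ norm is $\lesssim N^{-1-5r+}$. By \eqref{eq: tails} and \eqref{eq: nu size}, the last three terms have the same bound in $L^1L^2$. Finally, \eqref{eq: parameters} gives
\[
N^{-1-5r}=N^{5(r_*-r)+2\kappa-r}\Lambda^{-1}\tau_N\le N^{-r}\Lambda^{-1}\tau_N .
\]
All the estimates are multilinear, so they apply to differences. In Case 1, the factor $(N/N_1)^2$ absorbs the weight $N_1^\theta$ and the growth in \eqref{eq: crude}.
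\end{proof}

\subsection{The discrete evolution}
Let $z=\Phi(\tilde b)$ and $\cI=(|z_k|^2)_k$. For every $\xi$,
\begin{equation}\label{eq: z-b}
\|z-(b_k)_k\|_{\ell^2}\lesssim N^{-3r+}.
\end{equation}
Divide $[0,T]$ into $O(\Lambda)$ $N$-steps $I_m=[t_m,t_{m+1}]$. On $I_m$, let $U_m$ be the Duhamel integral, starting at $t_m$, of $\mathsf W_NX_\cR+Y'$. Define $e_m$ by
\begin{equation}\label{eq: discrete}
z_k(t)=\exp\Big(i\int_{t_m}^t\Xi_k\big(\cI(t_m),\nu(t')\big)dt'\Big)z_k(t_m)+e_{m,k}(t),\qquad t\in I_m .
\end{equation}

\begin{prop}\label{prop: discrete}
We have $e_m=U_m+O(N^{-r}\|U_m\|_S)$ in $L^\infty\ell^2$, and the Lipschitz estimates
\begin{align}
\E\sum_m\sup_{I_m}\|e_m\|_{\ell^2}&\lesssim\tau_NN^{0+},\label{eq: e}\\
\E\sup_t\|\cI(t)-\cI(0)\|_{\ell^1}&\lesssim\Lambda^{-1}N^{-2\kappa+},\label{eq: actions}\\
\E\Big|\sum_le^{ily}|b_l|^2-\mathcal G_y(\cI)\Big|&\lesssim(1+N|y|)N^{-1-4r+}.\label{eq: G}
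\end{align}
\end{prop}

\begin{proof}
On a step, $\|\tilde b\|_S\lesssim N^{-r+}$ and $\int\|\nu\|_\A\lesssim N^{-2r+}$. The integral equation for $\tilde b$ then shows that $\|U_m\|_S\lesssim N^{-r+}$ for every $\xi$. So Lemma \ref{lem: model} applies, and $e_m$ is the difference of the values of a bounded holomorphic map at $(\tilde b(t_m),U_m,\nu)$ and at $(\tilde b(t_m),0,\nu)$. Between these points, its derivative in $U$ is the identity up to $O(N^{-2r+})$. This proves the first assertion. Cauchy's estimates also give
\[
\|e_m-e'_m\|_{L^\infty\ell^2}\lesssim\|U_m-U'_m\|_S+dN^\theta\|U_m\|_S .
\]
By Lemma \ref{lem: strichartz}, \eqref{eq: step} and \eqref{eq: T}, we have the Lipschitz estimate $\E\|U_m\|_S\lesssim\Lambda^{-1}\tau_NN^{0+}$. Summing in $m$ proves \eqref{eq: e}.

Next, by \eqref{eq: discrete},
\begin{equation}\label{eq: increment}
\cI_k(t)-\cI_k(t_m)=2\Re\big(\bar z_k(t)e_{m,k}(t)\big)-|e_{m,k}(t)|^2 .
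\end{equation}
For every $\xi$, both $z$ and $e_m$ are $O(N^{-r})$ in $\ell^2$, and $z-z'$ is $O(dN^{\theta-r})$. So \eqref{eq: actions} follows from \eqref{eq: e}. Finally, \eqref{eq: G} follows from $\mathcal G_y(\cI)=\cH_y(b-\cT)$, \eqref{eq: Hy bounds} and \eqref{eq: T}.
\end{proof}

\section{Local well-posedness}\label{section: lwp}

\begin{lem}\label{lem: apriori}
There is $C_0=C_0(\alpha)$ such that, for $T=T(A)$ small, every smooth solution with $\|v(0)\|_{(0)}\le A/C_0$ satisfies $\|v(t)\|_{(0)}\le A$ on $[0,T]$. Moreover, for $N\gg N_*$,
\begin{equation}\label{eq: tail}
\sup_{[0,T]}\|P_Nv\|_2\le C_\alpha\sum_{L\approx N}\|P_Lv(0)\|_2+C_AN^{r-2\kappa+}.
\end{equation}
\end{lem}

\begin{proof}
Suppose that the bound $A$ holds on $[0,T]$. We have $\|z\|_{\ell^2}=\|\tilde b\|_2$. So \eqref{eq: discrete}, \eqref{eq: e} and \eqref{eq: T} give $\E\|b(t)\|_2\le\E\|b(0)\|_2+C_A\tau_NN^{0+}$, and \eqref{eq: tail} follows. Since $r-2\kappa<\sigma$, this yields $\|P_Nv\|_2\le\frac A2N^\sigma$ for large $N$. For the other $N$, the same bound follows from \eqref{eq: crude} and $\mathcal B\lesssim T^c$. A continuity argument concludes the proof.
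\end{proof}

\begin{lem}\label{lem: difference}
Let $\kappa>0$, let $v,v'$ be as in Lemma \ref{lem: apriori}, and put $d_0=\|v(0)-v'(0)\|_{(0)}$. If $T=T(A)$ is small enough, then $d\lesssim d_0^{\,\theta}$.
\end{lem}

\begin{proof}
For $N\ge N_*$ we have $\|z(0)-z'(0)\|_{\ell^2}\lesssim d_0N^{-r}$. The difference version of \eqref{eq: actions} gives
\[
\Lambda_N\,\E\sup_t\|\cI-\cI'\|_{\ell^1}\lesssim\rho_Nd_0+N^{\theta-2\kappa+}d .
\]
Insert this and \eqref{eq: G}, at each scale $L\ge N_*$, into \eqref{eq: nu}. The scales $L<N_*$ are estimated directly by $d$. At each time we get
\[
\E\|\nu-\nu'\|_\A\lesssim\sum_Lm_{N,L}\big(\rho_Ld_0+L^{\theta-2\kappa+}d\big)\lesssim Nd_0+N^{\theta-\kappa}d .
\]
By \eqref{eq: Xi}, the difference of the frequencies in \eqref{eq: discrete} has average $\ell^\infty$ norm bounded by the same quantity. Now subtract the two versions of \eqref{eq: discrete} and sum over $m$. The exponentials have modulus one, and $\tau_N\le N^{-r-2\kappa}$. Hence
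\[
\E\|z(t)-z'(t)\|_{\ell^2}\lesssim N^{-r}\big(Nd_0+N^{\theta-\kappa}d\big).
\]
Since $\Phi^{-1}$ is Lipschitz, \eqref{eq: T} lets us replace $z$ by $b$. So for all large $N$,
\[
N^{-\sigma}\|P_N(v-v')\|_2\le CNd_0+\tfrac12N^\theta d .
\]
For the other $N$, this follows from \eqref{eq: crude} when $T$ is small. The left side is also at most $2A$. Therefore $d\le C\sup_NN^{-\theta}\min(1,Nd_0)+\frac12d$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: lwp}]
Take $\sigma=-s$ and $\kappa>0$ satisfying \eqref{eq: parameters}. Let smooth data $g_n$ converge in a fixed ball of $H^s$, and let $u_n$ be the solutions. Choose $A$ large in terms of the radius. Lemmas \ref{lem: apriori} and \ref{lem: difference} apply to $v_n=\Psi^{-1}(u_n)$. By Proposition \ref{prop: normal form}(a), $u_n$ is Cauchy for $\sup_{[0,T]}\|\cdot\|_{(1)}$. By the same proposition and \eqref{eq: tail}, for large $N$,
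\[
\sup_{[0,T]}N^s\|P_Nu_n\|_2\lesssim\sum_{L\approx N}L^s\|P_Lg_n\|_2+N^{-c}.
\]
So the high frequency tails in $H^s$ are small uniformly in $n$ and $t$, and $u_n$ converges in $C([0,T],H^s)$. This holds for every convergent sequence of smooth data. The limit therefore defines a continuous extension of the solution map. Negative times follow from the symmetry $(x,t)\mapsto(-x,-t)$.
\end{proof}

\section{Non-uniqueness below the threshold}\label{section: ill}

\subsection{A chain of pendula}
The next lemma concerns weakly coupled pendula which start at their unstable equilibria. If the fastest one is displaced, they all fall in turn, in the direction of that displacement.

\begin{lem}\label{lem: chain}
Let $a>0$ be small, then let $w>0$ be small in terms of $a$, and then let $\eta>0$ be small in terms of $w$. Assume that
\[
w_0=1,\qquad w_1=w,\qquad|w_n|\le(Cw)^n,\quad|w_{-n}|\le w^{n/2}\quad(n\ge1).
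\]
Assume that $\lambda_{j+1}/\lambda_j=2+o(1)$ uniformly as $w\to0$, and that $\lambda_{j_0}T\ge4\log\frac1w$. Let $\varphi_j$, $j_0\le j\le J$, satisfy
\[
\Big|\ddot\varphi_j-\sum_lw_{l-j}\lambda_l^2\sin\varphi_l\Big|\le\eta^2\lambda_j^2\quad\text{on }[0,T],
\]
with zero Cauchy data except for $\varphi_J(0)=a$. Put $y_j=\varphi_j+\dot\varphi_j/\lambda_j$. Then there are times $t_j\le3\lambda_j^{-1}\log\frac1w$ such that $y_j(t_j)=a$ and $y_j\ge-a/2$ on $[0,t_j]$. The smallness conditions do not depend on $J$.
\end{lem}

\begin{proof}
Let $E_l=|\varphi_l|+|\dot\varphi_l|/\lambda_l$ and $\tilde E_l=(E_l-\eta\lambda_lt)_+$. We show by downward induction that, at a time $t_j$,
\begin{equation}\label{eq: induction}
y_j=E_j=a,\qquad\tilde E_{j-m}\le a^{3/4}w^{(3m+1)/4}\quad(m\ge1).
\end{equation}
This holds at $t_J=0$. Assume it at $t_j$, and use the time $s=\lambda_{j-1}(t-t_j)\in[0,\log\frac1w]$.

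On bounded $s$-intervals, $\varphi_j$ is within $o(1)$, as $w\to0$, of a solution of $\varphi''=4\sin\varphi$ with $y=E=a$ at $s=0$. That solution satisfies $|\varphi|\le ae^{2s}$. After translation by $s_a=\frac12\log\frac8a$, it converges locally uniformly as $a\to0$ to the separatrix $\varphi_*(s)=4\arctan e^{2s}$. Integration by parts gives
\[
\int_\R e^{-s}\,4\sin\varphi_*\,ds=\int_\R e^{-s}\varphi_*\,ds>0 .
\]
Using $|\sin\varphi_j|\le1$ for $s\ge s_a+C$, with $C$ large, we conclude that
\begin{equation}\label{eq: kick}
\int e^{-s}|\sin\varphi_j|\,ds\lesssim a^{\frac12},\qquad\int_0^se^{-s'}\sin\varphi_j\,ds'\gtrsim a^{\frac12}\quad\text{for }s\ge s_a+C .
\end{equation}

For the slower pendula we have
\[
\dot E_l\le\lambda_l\Big(E_l+\sum_{n\ne0}5^{\max(n,0)}|w_n||\sin\varphi_{l+n}|+\eta^2\Big).
\]
Passing from $E$ to $\tilde E$ replaces $\eta^2$ by at most $2\eta\lambda_lt+\eta^2-\eta$. This is negative if $\lambda_lt\le\frac13$. Otherwise $j-l$ is bounded in terms of $w$, and the term is negligible by the choice of $\eta$. So $E=E_{j-1}$ and $\cN=\sup_{m\ge2}w^{-(3m+1)/4}\tilde E_{j-m}$ satisfy
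\[
E'\le E+5w|\sin\varphi_j|+Cw^2(1+\cN),\qquad\cN'\le\tfrac23\cN+Cw^{-\frac34}E+Cw^{\frac14}.
\]
Initially $E\le2a^{3/4}w$ and $\cN\le1$. By \eqref{eq: kick} and a continuity argument,
\begin{equation}\label{eq: EN}
E\lesssim a^{\frac12}we^s,\qquad\cN\lesssim e^{2s/3}+a^{\frac12}w^{\frac14}e^s .
\end{equation}

The function $y=y_{j-1}$ satisfies
\[
y'=y+(4+o(1))w\sin\varphi_j+O\big(E^3+w^2(1+\cN)\big).
\]
By \eqref{eq: kick} and \eqref{eq: EN}, $y$ is positive and comparable to $a^{1/2}we^s$ as long as $s\ge s_a+C$ and $we^s\le a^{1/3}$. Before that range, $y=O(w)$. So $y$ reaches $a$ for the first time at some $t_{j-1}$, where $we^s\approx a^{1/2}$.

The function $x=\varphi_{j-1}-\varphi_{j-1}'$ satisfies $x'=-x+O(E^3+w)$. Thus $|x|\lesssim a^3+w$, and $E=\max(|x|,|y|)=a$ at $t_{j-1}$. Also $\cN\le a^{3/4}w^{-3/4}$ throughout $[t_j,t_{j-1}]$, by \eqref{eq: EN}. This proves \eqref{eq: induction} for $j-1$. It also proves $y_l\ge-a/2$ on $[t_j,t_{j-1}]$ for all $l<j$. The bound on $t_j$ follows by summing $t_{j-1}-t_j\le\lambda_{j-1}^{-1}\log\frac1w$.
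\end{proof}

\subsection{The initial data}
Fix $\alpha\in\mathscr D$, a nondegenerate resonance $q\in\Z^5$, and $s<s_\alpha$. Let $R$ be a large power of $2$. Define $\varsigma$ by $R^{5\varsigma}=4$, and take
\[
\sigma=\tfrac{3\alpha-2}5+\varsigma,\qquad r=r_*-\varsigma,\qquad\kappa=-3\varsigma .
\]
For large $R$, \eqref{eq: parameters} holds and $s<-\sigma$. So Sections \ref{section: normal form}--\ref{section: coordinates} and Lemma \ref{lem: apriori} apply. In the rest of the paper, the exponents $c$ in gains $N^{-c}$ do not depend on $R$. They therefore absorb losses $N^{O(\varsigma)}$. We choose $R$ first, and then a large $j_0$.

From now on $N_j=R^j$ and $k_{j,a}=N_jq_a$. For a real function $v$, write
\[
V_j=\prod_{a=1}^5v_{k_{j,a}}=|V_j|e^{i\phi_j}.
\]
By (N2), there are $\bar x_a>0$ with $\sum c_a\bar x_a=0$. We use data supported on the modes $\pm k_{j,a}$, $j_0\le j\le J$, with prescribed phases $\phi_j(0)$ and with
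\[
|v_{k_{j,1}}|^2=x_jN_j^{2\sigma},\qquad v_{k_{j,a}}=\bar x_a^{1/2}N_j^\sigma\quad(a\ge2).
\]
The numbers $x_j$ will be close to $\bar x_1$. These data are uniformly bounded in $\|\cdot\|_{(0)}$. Lemma \ref{lem: apriori} controls their solutions on an interval $[0,T]$ independent of $j_0$ and $J$. The solutions have Fourier support in $N_{j_0}\Z$.

We choose $x_j$ so that the detunings
\[
\Delta_j=\E\sum_a\operatorname{sgn}(q_a)\,\Xi_{|k_{j,a}|}\big(\cI(0),\nu(0)\big)
\]
vanish. Each term is computed in the window containing $|k_{j,a}|$. Since $\sum_a\omega(k_{j,a})=0$, formulas \eqref{eq: Xi}, \eqref{eq: match} and \eqref{eq: z-b} give
\[
\rho_{N_j}^{-1}\Delta_j=c_1(x_j-\bar x_1)+O(R^{-c})+O(N_j^{-r}).
\]
The first error comes from the terms of \eqref{eq: shift} that belong to other quintuples. It does not depend on the phases, and its constant is independent of $R$. The Lipschitz constants of both errors in $(x_l)\in\ell^\infty$ obey the same bounds as the errors. By the contraction principle, the system $\Delta_j=0$ has a unique solution near $\bar x_1$, and $x_j=\bar x_1+O(R^{-c})$.

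Changing $\phi_J(0)$ changes the datum by $O(N_J^{-\theta})$ in $\|\cdot\|_{(1)}$. It therefore changes the second error by $O(N_j^{\theta-r}N_J^{-\theta})$. Hence
\begin{equation}\label{eq: top phase}
\text{changing }\phi_J(0)\text{ changes }(x_j)_j\text{ by }O(N_J^{-c})\text{ in }\ell^\infty .
\end{equation}

\subsection{Reduction to the chain}
\begin{lem}\label{lem: amplitude}
For $j\geq j_0$, the coefficient of the monomial $V_j$ in $\cR_5$ is $\mathfrak a_j=8N_j^{-2\alpha}\mathcal A(q)$.
\end{lem}

\begin{proof}
Write $k_a=k_{j,a}$. Consider the formal solution $u$ with linear part $\sum_{a\le4}\varepsilon_ae^{i(k_ax+\omega(k_a)t)}$, where $\varepsilon_a^2=0$ and each term of order at most three is a multiple of a product of these waves. No resonance occurs at those orders, by \eqref{eq: resonance}. The coefficient belonging to $\{a,b\}$ is $-2p(k_a,k_b)$. The one belonging to the complement of $e$ in $\{1,2,3,4\}$ is $4p(k_e,k_5)\sum p(k_a,k_b)$, summed over the pairs in that complement. Here we used that $q$ is resonant. At order four we therefore find a term linear in $t$, with coefficient $-8ik_5\mathcal A(k)$.

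The same computation for $v=\Psi^{-1}(u)$ gives the coefficient $-ik_5\mathfrak a_j$, because there are no quadratic terms in its equation on $N_j\Z$. The map $\Psi$ is independent of time and tangent to the identity, so the two coefficients agree.
\end{proof}

\begin{prop}\label{prop: chain}
Let $G_{jl}=\sum_{a,b}k_{j,a}k_{l,b}\tilde h(k_{j,a},k_{l,b})$. For the data above, uniformly in $J$ and $t\in[0,T]$,
\[
\phi_j(t)=\phi_j(0)+\int_0^t(t-t')\sum_l2G_{jl}\,\mathfrak a_l|V_l(0)|\sin\phi_l(t')\,dt'+O(N_j^{-c}).
\]
\end{prop}

\begin{proof}
Here $\tau_NN^{0+}\le N^{-2r}$. So \eqref{eq: discrete}, \eqref{eq: e} and \eqref{eq: z-b} give
\begin{equation}\label{eq: concentration}
\big\||v_k(t)|-|v_k(0)|\big\|_{\ell^2(|k|\approx N)}\lesssim N^{\sigma-r}.
\end{equation}
Let $v^\sharp$ be the projection of $v$ to the modes $\pm k_{l,b}$. Put $b^\sharp=\mathsf W_Nv^\sharp$ and $Y^\sharp=\mathsf W_NX_{\cR_5}(v^\sharp)$. Let $U^\sharp_m$ be the Duhamel integral of $Y^\sharp$ on $I_m$. Since $\|P_Lv^\sharp\|_\infty\lesssim L^\sigma$, \eqref{eq: main count} gives $\|Y^\sharp\|_2\lesssim\tau_N$. By \eqref{eq: concentration}, Proposition \ref{prop: normal form}(c) applies with a positive value of $\kappa$ that depends only on $\alpha$. Together with \eqref{eq: T}, it gives
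\[
\E\|U_m-U_m^\sharp\|_S\lesssim N^{-c}\Lambda^{-1}\tau_N .
\]
For $t,t'\in I_m$, \eqref{eq: discrete} and \eqref{eq: concentration} show that
\[
e^{-i(t-t')\omega_N(k)}z_k(t)=b^\sharp_k(t')+O\big(N^{-2r}+\|U_m\|_S\big)\quad\text{in }\ell^2 .
\]
Insert these facts and the first assertion of Proposition \ref{prop: discrete} into \eqref{eq: increment}, and sum over $m$. We obtain
\begin{equation}\label{eq: action law}
\E\sup_t\Big\|\cI_k(t)-\cI_k(0)-\int_0^t2\Re\big(\overline{b_k^\sharp}\,Y_k^\sharp\big)dt'\Big\|_{\ell^1}\lesssim\Lambda^{-1}N^{-c}.
\end{equation}

If five of the numbers $\pm k_{l,b}$ add up to zero and $R$ is large, then those with the same $l$ add up to zero. By (N4), the only monomials of $\cR_5$ in these modes are $V_l$ and $\overline{V_l}$. So, in the normalization of $v$, the integral in \eqref{eq: action law} assigns to $|v_{k_{l,b}}|^2$ the increment
\begin{equation}\label{eq: v increment}
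2k_{l,b}\,\mathfrak a_l\int_0^t|V_l|\sin\phi_l\,dt',
\end{equation}
and it assigns zero to all other modes. By \eqref{eq: concentration}, we may replace $|V_l|$ by $|V_l(0)|$.

Now use \eqref{eq: G}, \eqref{eq: actions} and \eqref{eq: action law} at every scale $L$ in \eqref{eq: nu}. The nonlinear part of $\mathcal G_y$ has Lipschitz constant $O(L^{-2r})$, and $\sum_Lm_{N,L}L^{-c}\lesssim N^{-c/2}$. Thus, up to an average error $O(N^{-c})$ in $\A$, the change of $\nu$ is the one induced by the increments \eqref{eq: v increment}. Let $k\in W_N$ and $t\in I_m$. By \eqref{eq: Xi} and \eqref{eq: match}, with an average error $O(N^{-c})$,
\[
\Xi_k\big(\cI(t_m),\nu(t)\big)-\Xi_k\big(\cI(0),\nu(0)\big)=k\sum_{l,b}\tilde h(k,k_{l,b})\,2k_{l,b}\,\mathfrak a_l|V_l(0)|\int_0^t\sin\phi_l\,dt'.
\]

Finally let $k=|k_{j,a}|$. For every $\xi$ we have $|z_k|\approx N^{-r}$ and $\arg z_k=\arg v_k+O(N^{-r})$. On a step, the change of $\arg z_k$ differs from the phase in \eqref{eq: discrete} by $O(N^r\sup\|e_m\|_{\ell^2})$. No multiple of $2\pi$ is lost here: the discrepancy is independent of $\xi$ up to $O(N^{-r})$, and it is small for some $\xi$. By \eqref{eq: e}, these errors add up to $N^{r+}\tau_N\lesssim N^{-c}$ on average. Sum over $m$ and $a$, average in $\xi$, and use $\Delta_j=0$.
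\end{proof}

\subsection{Proof of non-uniqueness}
\begin{proof}[Proof of Theorem \ref{thm: ill}]
By homogeneity and (N2), $G_{ll}=N_l^{2-\alpha}\sum q_bc_b\ne0$. For $l>j$, expand $G_{jl}=G_{lj}$ using \eqref{eq: h}. The first two terms vanish, because $\sum q_a=\sum\omega(q_a)=0$. So, as $R\to\infty$,
\[
G_{jl}=-4h_2N_j^3N_l^{-1-\alpha}\Big(\sum_aq_a^3\sum_bq_b|q_b|^{-\alpha-2}+o(1)\Big).
\]
Put $w_{l-j}=G_{jl}/G_{ll}$. By (N3), there is $G_*\ne0$ such that
\[
w_n=(G_*+o(1))R^{-3n},\qquad w_{-n}=(G_*+o(1))R^{-(1+\alpha)n}\qquad(n\ge1).
\]
By (N1), the numbers $2G_{ll}\mathfrak a_l|V_l(0)|$ are nonzero and have a common sign. Call their absolute values $\lambda_l^2$. They equal a constant times $x_l^{1/2}N_l^{2-3\alpha+5\sigma}=x_l^{1/2}4^l$. If the common sign is negative, we shift every $\phi_j$ by $\pi$. If $G_*<0$, we then replace $\phi_j$ by $(-1)^j\phi_j$, so that $w=w_1>0$. With these conventions, define
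\[
\varphi_j(t)=\phi_j(0)+\int_0^t(t-t')\sum_lw_{l-j}\lambda_l^2\sin\phi_l\,dt'.
\]
Proposition \ref{prop: chain} says that $\varphi_j=\phi_j+O(N_j^{-c})$.

Let $v^{J,\pm}$ be the solutions with $\phi_J(0)=\pm a$ and $\phi_j(0)=0$ for $j<J$. Choose $a$ small, then $R$ large, and then $j_0$ large. Lemma \ref{lem: chain} applies to $\pm\varphi_j^{J,\pm}$, and gives times $t_j^{J,\pm}$. At the earlier of these two times,
\begin{equation}\label{eq: separation}
y_j^{J,+}-y_j^{J,-}\ge a/2 .
\end{equation}
That time is $O(2^{-j})$, uniformly in $J$.

The solutions $v^{J,\pm}$ are bounded in $\|\cdot\|_{(0)}$. By \eqref{eq: crude} and Lemma \ref{lem: beta}, applied on subintervals, each Fourier coefficient is equicontinuous in time. Since $s<-\sigma$, a subsequence converges in $C([0,T],H^s)$ to limits $v^\pm$. By \eqref{eq: top phase}, $v^+(0)=v^-(0)$.

Suppose that $v^+=v^-$ on $[0,T']$. Then $\sin\phi_l^{J,+}-\sin\phi_l^{J,-}\to0$ uniformly on $[0,T']$ for each $l$. By dominated convergence, $y_j^{J,+}-y_j^{J,-}\to0$ uniformly there for each $j$. For large $j$, this contradicts \eqref{eq: separation}.

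Finally put $u^{J,\pm}=\Psi(v^{J,\pm})$. These are smooth solutions of the original equation. By Proposition \ref{prop: normal form}(a), they converge in $C([0,T],H^s)$ to $u^\pm=\Psi(v^\pm)$. The two limits have the same initial value $g$, and they differ on every interval $[0,T']$. The datum $g$ is bounded in $\|\cdot\|_{(0)}$ and has Fourier support in $N_{j_0}\Z$. So $\|g\|_{H^s}\to0$ as $j_0\to\infty$.
\end{proof}

\end{document}
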